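\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\xx}{\langle\xi\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\begin{document}

\title{Mach waves for steady solutions of the Boltzmann equation in two dimensions in the presence of an obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a gas of hard spheres stream at any supersonic speed past a convex cylinder which is small compared with the mean free path and reflects molecules by Maxwell's law. Then the steady Boltzmann equation has a nonnegative solution which, up to an error $O(|x|^{-3/5})$, is the sum of the free stream, a Gaussian wake, and two self-similar solutions of the Burgers equation carried by the Mach lines. These waves have size $|x|^{-1/2}$. Their masses are explicit functions of the drag, the lift and the heat transfer, and the two Mach waves do not both vanish. The far field is obtained from linear fixed point problems in Fourier space.
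\end{abstract}

\tableofcontents

\section{Introduction}

We study the steady Boltzmann equation outside a convex plane obstacle, for a gas which is supersonic at infinity. Ukai and Asano \cite{UA} proved existence and stability of steady flow past a body in dimension at least three, for a small velocity at infinity. Later work allows a temperature difference \cite{UYZ} and treats the limit of small Mach and Knudsen numbers \cite{EGM}, again in space rather than in the plane. See \cite{Mas} for a general account of stationary kinetic problems, and \cite{GNP} for slow plane flows of a compressible viscous fluid.

Plane supersonic flow has a far field of a different kind. The obstacle emits waves along the two Mach lines, and at distance $t$ they have amplitude $t^{-1/2}$ and width $t^{1/2}$. With this scaling the quadratic term is as large as the diffusion at every distance, however weak the waves are. Formal arguments therefore predict that the far field solves the Burgers equation; see Chong and Sirovich \cite{CS}. Analogous diffusion waves are well understood for initial value problems in one space dimension \cite{Liu,Kaw}. As far as we know, the prediction has not been proved for a steady flow past a body, kinetic or viscous. Our purpose is to construct plane supersonic solutions of the Boltzmann equation and to prove it for them.

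The method comes from the work of Boeckle and Wittwer \cite{BW} on incompressible flow along a wall, which builds on \cite{HW}. They obtain decay in direct space from the derivative of the Fourier transform. A derivative of a convolution can be put on one factor. Hence, once the solution is known, its derivative solves a \emph{linear} fixed point problem with a small coefficient, and what is needed is a convolution estimate which tolerates singularities. In our problem the transform is singular along three lines, and derivatives have to be replaced by finite differences. A second linear problem of the same form controls the distance to the Burgers waves. No pointwise bound on a Green's function is required. We also use a splitting in the manner of Caflisch \cite{Caf}, an elementary form of velocity averaging \cite{GLPS}, and Chapman--Enskog correctors as in \cite{BGL}. Close to the obstacle we iterate over collisions, as is customary in small domains \cite{Mas,CHKS}.

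\bigskip

Let $x\in\R^2\simeq\R^2\times\{0\}$, $v\in\R^3$, $\bar v=(v_1,v_2)$ and $\vv=(1+|v|^2)^{1/2}$. All functions will be even in $v_3$. Let $\mathcal O$ be a nonempty open convex subset of the unit disk with $C^1$ boundary, let $\Omega=\R^2\setminus\eps\overline{\mathcal O}$, and let $n$ be the unit normal pointing into $\Omega$. The Knudsen number is of order $1/\eps$. The problem reads
\begin{align}
v\cdot\nabla_xF&=Q(F,F)&&\text{in }\Omega\times\R^3,\label{B}\\
F&=\mathcal RF&&\text{for }x\in\partial\Omega,\ v\cdot n>0,\label{BC}\\
F&\to M=(2\pi)^{-3/2}e^{-|w|^2/2}&&\text{as }|x|\to\infty,\label{Inf}
\end{align}
where $w=v-\mathbf U$ and $\mathbf U=(U,0,0)$. The collision operator is $Q(f,g)=Q^+(f,g)-\frac12f\nu(g)-\frac12g\nu(f)$, with
\[
Q^+(f,g)=\iint|v-v_*|f(v')g(v_*')\,d\sigma\,dv_*,\qquad \nu(g)=\int|v-v_*|g(v_*)\,dv_* .
\]
Here $v',v'_*=\frac12(v+v_*\pm|v-v_*|\sigma)$ and $d\sigma$ is the uniform probability on $S^2$, so that $Q^+$ and $Q$ are symmetric. For $\alpha\in[0,1]$ and a wall temperature $T>0$,
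\[
\mathcal RF(v)=(1-\alpha)F(v-2(v\cdot n)n)+\frac{\alpha\,e^{-|v|^2/2T}}{2\pi T^2}\int_{u\cdot n<0}|u\cdot n|F(u)\,du .
\]
We fix $0<\vartheta<\frac12\min\{1,1/T\}$ and set $G=\vv^{-4}e^{-\vartheta|v|^2}$. A solution is a function with $F/G$ bounded which satisfies \eqref{B} in distributions. It is absolutely continuous along almost every characteristic, so it has traces. Pointwise inequalities are meant almost everywhere.

Let $\mathcal J(\varphi)=\int_{\partial\Omega}\int(v\cdot n)\varphi F\,dv\,dS$. Then $\mathcal J(1)=0$, the drag and the lift are $D_i=-\mathcal J(v_i)$ for $i=1,2$, and $\Theta=\mathcal J(|w|^2/2)$ is the heat given to the gas plus $UD_1$. Let $L=-2Q(M,\cdot)$, acting on $\mathcal H=L^2(M^{-1}dv)$. The viscosity $\mu$ and the heat conductivity $\kappa$ are the values of $\langle L^{-1}f,f\rangle_{\mathcal H}$ at $f=w_1w_2M$ and at $f=\frac12w_2(|w|^2-5)M$.

The speed of sound is $c=\sqrt{5/3}$. For $U>c$ put $a=\sqrt{U^2-c^2}$. The directions of the wake and of the Mach lines, and their normals, are
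\[
e_0=(1,0),\quad\omega_0=(0,1),\qquad e_\pm=(a,\pm c)/U,\quad\omega_\pm=(-c,\pm a)/U .
\]
We attach to them the modes
\[
\varphi_1=w_1,\qquad\varphi_2=\tfrac12(|w|^2-5),\qquad\varphi_\pm=\tfrac13|w|^2+c\,\omega_\pm\cdot w .
\]
Let $\mathcal G_k(t,y)=(4\pi kt)^{-1/2}e^{-y^2/4kt}$ for $t>0$, and $\mathcal G_k=0$ for $t\le0$. Given masses $m_1,m_2,m_\pm$, define
\begin{gather}
W_1=m_1\mathcal G_{\mu/U}(x_1,x_2),\qquad W_2=m_2\mathcal G_{2\kappa/(5U)}(x_1,x_2),\label{wake}\\
W_\pm=\frac d\beta\,\frac{(e^{\beta m_\pm/d}-1)\,\mathcal G_{d/a}(t,y)}{1+(e^{\beta m_\pm/d}-1)\int_y^\infty\mathcal G_{d/a}(t,y')\,dy'},\qquad(t,y)=(x\cdot e_\pm,x\cdot\omega_\pm),\label{mach}
\end{gather}
where $\beta=\frac23c$ and $d=\frac23\mu+\frac2{15}\kappa$. By the Hopf--Cole transformation, for $t>0$,
\[
a\,\partial_tW_\pm+\beta\,\partial_y(W_\pm^2)=d\,\partial_y^2W_\pm,\qquad\int W_\pm\,dy=m_\pm .
\]
We can now state the result.

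\begin{theorem}\label{main}
Let $U>c$, $\alpha\in[0,1]$ and $T>0$. There are $\eps_0,C>0$ such that, for $0<\eps\le\eps_0$, problem \eqref{B}--\eqref{Inf} has a solution $0\le F\le CG$ which satisfies
\begin{equation}\label{asy}
\Big|F-M-\sum_{i\in\{1,2,+,-\}}W_i(x)\varphi_iM\Big|\le C|x|^{-3/5}G\qquad\text{for }|x|\ge3,
\end{equation}
with the masses
\begin{equation}\label{masses}
m_1=-\frac{D_1}U,\qquad m_2=\frac{2\Theta}{5U},\qquad m_\pm=\frac1a\Big(\frac\Theta5+\frac{D_1}{2U}\Big)\mp\frac{3c}{10U}D_2 .
\end{equation}
Moreover $m_1\le-\eps/C$ and $m_++m_-\ge\eps/C$.
\end{theorem}

Thus $F-M$ has the exact order $|x|^{-1/2}$ along the wake and along at least one Mach line. The profile of that Mach wave is not Gaussian, so the linearized equation does not give even the leading term at infinity. The theorem is limited to large Knudsen numbers. We do not claim that the exponent $3/5$ is optimal, nor uniqueness outside the set in which the solution is constructed.

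\bigskip

Section~\ref{red} replaces the obstacle by a localized source, and Section~\ref{int} gives the integral equations. The function spaces are introduced in Section~\ref{fun}. Section~\ref{exi} states the main estimates and deduces Theorem~\ref{main} from them. They are proved in Sections~\ref{con}--\ref{near}. Two appendices treat the collision operator and the free molecular fluxes.

\section{Reduction to a problem in the whole plane}\label{red}

The perturbation $F-M$ is not small, since molecules coming from the obstacle carry a distribution unrelated to $M$. Away from the obstacle, however, they occupy few directions. Let $\delta=\eps^{1/2}$, let $\chi$ be the indicator function of $\{|x|<\delta\}$, and write
\[
F=H+b,\qquad H=M+g,\qquad Z=Q^+(b,2H+b)-H\nu(b).
\]
Then $Q(F,F)=Q(H,H)+Z-\nu(F)b$. So $F$ solves \eqref{B} and \eqref{BC} provided that
\begin{align}
&(v\cdot\nabla+L)g=Q(g,g)+s\quad\text{in }\R^2\times\R^3,\label{far}\\
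&v\cdot\nabla b+\nu(F)b=\chi Z\quad\text{in }\Omega\times\R^3,\qquad s=(1-\chi)Z,\label{nearb}\\
&b=\mathcal Rb+\mathcal RH-H\quad\text{for }x\in\partial\Omega,\ v\cdot n>0 .\label{nearbc}
\end{align}
The far field $g$ will be small. The near field $b$ will be bounded and exponentially localized.

We write $L=\nu-K$, with $\nu=\nu(M)$ and $Kf=2Q^+(M,f)-M\nu(f)$. The kernel of $L$ is $\mathcal N=\operatorname{span}\{1,w_1,w_2,|w|^2\}M$. The orthogonal projection $P$ onto $\mathcal N$ is given by moments, so it extends to functions bounded by a multiple of $\vv G$. We have $PQ=0$.

On $\mathcal N$, the symmetric operator $A(\xi)=P(\xi\cdot v)P$ has the eigenvalues $\xi\cdot\mathbf U$ (twice) and $\xi\cdot\mathbf U\pm c|\xi|$. For $j\in\{0,+,-\}$ let $P_j$ be the orthogonal projection onto $\mathcal N_j=\ker A(\omega_j)$. Then
\[
\mathcal N_0=\operatorname{span}\{\varphi_1M,\varphi_2M\},\qquad\mathcal N_\pm=\operatorname{span}\{\varphi_\pm M\}.
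\]
The functions $\varphi_1M$ and $\varphi_2M$ are orthogonal, and $\int\varphi_i^2M=1,\frac52,\frac{10}3$ for $i=1,2,\pm$. With $a_0=U$ and $a_\pm=a$ we have
\begin{equation}\label{PP}
P_j(e_j\cdot v)P_j=a_jP_j,\qquad P_j(e_l\cdot v)P_l=0\quad(l\ne j).
\end{equation}
The first identity follows from parity and from $\int w_1^2\varphi_2M=0$. The second holds because $e_l$ is a linear combination of $\omega_j$ and $\omega_l$.

\section{Integral equations}\label{int}

Let $\underline M(v)>0$ be the minimum of $M(v)$ and of the values $\mathcal RM(v)$ over all unit vectors $n\in\R^2$. Fix $\nu_0>0$ such that $\nu(\underline M)\ge4\nu_0\vv$.

We begin with the near field. Let $x_t=x-t\bar v$, let $t_b\in(0,\infty]$ be the first time at which $x_t$ meets the obstacle, and let $\Sigma=\{(x,v):t_b<\infty\}$. Consider, for $\lambda(x,v)\ge2\nu_0\vv$, the equation $v\cdot\nabla b+\lambda b=z$ with the boundary condition $b=\mathcal Rb+\psi$. By convexity, a molecule arriving at the wall has not met it before. Hence the only solution with $b/G$ bounded is
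\begin{equation}\label{T}
\mathcal T_\lambda[z,\psi]=b^\circ+\one_\Sigma\,\theta_{t_b}(\mathcal Rb^\circ+\psi)(x_{t_b},v),\qquad b^\circ=\int_0^{t_b}\theta_t\,z(x_t,v)\,dt,
\end{equation}
where $\theta_t=\exp(-\int_0^t\lambda(x_{t'},v)dt')$. The map $\mathcal T_\lambda$ preserves positivity.

For the far field, let $Sz=\int_0^\infty e^{-\nu t}z(x_t,v)\,dt$. We normalize the Fourier transform by $f=\int e^{i\xi\cdot x}\hat f\,d\xi$, and put
\[
R(\xi)=(i\xi\cdot v+L)^{-1},\qquad(\hat f\circledast\hat g)(\xi)=\int Q\big(\hat f(\xi-\xi'),\hat g(\xi')\big)\,d\xi' .
\]
The source $s$ is rough in $x$, so we separate the first forty collisions. We write $g=g_0+g_1$, where
\begin{align}
g_0&=\sum_{l=0}^{39}S(KS)^lz,&z&=s+Q(g_0,g_0+2g_1),\label{g0}\\
\hat g_1&=R\,(\hat z_*+\hat g_1\circledast\hat g_1),&z_*&=(KS)^{40}z .\label{g1}
\end{align}
Since $(v\cdot\nabla+L)g_0=z-z_*$, these equations imply \eqref{far}.

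Let $\Delta_hf=f(\cdot+h)-f$ and $\hat q=\hat g_1\circledast\hat g_1$. From \eqref{g1} we obtain
\begin{align}
\Delta_h\hat g_1&=\Delta_h(R\hat z_*)+(\Delta_hR)\,\hat q(\cdot+h)+R\,(\hat g_1\circledast\Delta_h\hat g_1),\label{D1}\\
\Delta_h^2\hat g_1&=\Delta_h^2(R\hat z_*)+(\Delta_h^2R)\,\hat q(\cdot+2h)\notag\\
&\quad+2(\Delta_hR)(\hat g_1\circledast\Delta_h\hat g_1)(\cdot+h)+R\,(\Delta_h\hat g_1\circledast\Delta_h\hat g_1).\label{D2}
\end{align}
For given $g_1$, equation \eqref{D1} is linear in $\Delta_h\hat g_1$. It plays the role which the equation for $\partial_k\hat\omega$ plays in \cite{BW}.

\section{Functional framework}\label{fun}

The symbol $\lesssim$ hides constants which may depend on $U,\alpha,T,\vartheta$ and $\mathcal O$, but not on $\eps$. Let $E$ and $E_1$ be the spaces of functions of $v$ with the norms $|f|_E=\|f/G\|_\infty$ and $|f|_{E_1}=\|f/(\vv G)\|_\infty$. Let $\mathcal B$ and $\mathcal B_1$ be the spaces of functions of $(x,v)$ with the norms $\|e^{\nu_0|x|}f/G\|_\infty$ and $\|e^{\nu_0|x|}f/(\vv G)\|_\infty$.

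In Fourier space we use the Lorentz spaces $L^{p,r}(\R^2)$ of scalar or strongly measurable $E$-valued functions, and we set $\mathcal D=L^1\cap L^{3/2,\infty}$. The singularities are measured by
\[
\tau_j=\xi\cdot e_j,\qquad\varrho_j=|\tau_j|+|\xi|^2,\qquad\varrho=\min\{1,\varrho_0,\varrho_+,\varrho_-\}.
\]
The function $\varrho$ has Lipschitz constant at most $3$, it equals $1$ for $|\xi|\ge1$, and
\begin{equation}\label{meas}
|\{\varrho<r\}|\le12\,r^{3/2}\qquad(0<r\le1).
\end{equation}
The sectors $\Gamma_j=\{|\tau_j|=\min_l|\tau_l|\}$ cover the plane, and $|\tau_l|\gtrsim|\xi|$ in $\Gamma_j$ for $l\ne j$. Since $(\xi\cdot\mathbf U)^2-c^2|\xi|^2=U^2\tau_+\tau_-$, every eigenvalue of $A(\xi)$ has modulus $\gtrsim\min_j|\tau_j|$.

Finally, for $0\le\phi(v)\le1$ we put $[\phi]=(\int\phi\vv^{-4}dv)^{1/5}$.

\begin{lemma}\label{coll}
We have $Q^+(G,G)\lesssim\vv^{-1}G$ and $Q^+(G\phi,G)+G\nu(G\phi)\lesssim[\phi]\vv G$.
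\end{lemma}

The proof is in Appendix~\ref{appA}. In particular, the maps $Q:E\times E\to E_1$ and $K:\mathcal B\to\mathcal B_1$ are bounded. So is $S:\mathcal B_1\to\mathcal B$, because $\nu\ge4\nu_0\vv$.

\section{Existence of solutions}\label{exi}

\begin{lemma}\label{res}
For $\xi\ne0$ the operator $R(\xi):E_1\to E$ exists, and
\begin{equation}\label{R1}
|R(\xi)f|_E\lesssim\varrho^{-1}\big(|Pf|_E+\min\{1,|\xi|\}\,|f|_{E_1}\big).
\end{equation}
In particular, $|Rf|_E\lesssim\varrho^{-1/2}|f|_{E_1}$ if $Pf=0$. For $\xi\in\Gamma_j$ with $|\xi|\le1$,
\begin{equation}\label{R2}
|R(\xi)f|_E\lesssim\varrho^{-1}|P_jf|_E+|\xi|^{-1}|f|_{E_1}.
\end{equation}
Moreover, $L^{-1}$ maps $E_1\cap\mathcal H\cap\ker P$ into $E$.
\end{lemma}

\begin{proof}
See Section~\ref{secres}.
\end{proof}

\begin{lemma}\label{conv}
Let $1<p<3$, $1\le r\le\infty$ and $1/q=1/p-1/3$. For scalar functions $\gamma$ and $u$,
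\begin{align*}
\|\gamma*u\|_{L^{q,r}}+\|\varrho^{-1/2}(\gamma*u)\|_{L^{p,r}}&\lesssim\|\gamma\|_{\mathcal D}\|u\|_{L^{p,r}},\\
\|\varrho^{-1/2}(\gamma*u)\|_{L^1}&\lesssim\|\gamma\|_{\mathcal D}\|u\|_{L^1\cap L^{p,r}},
\end{align*}
with constants depending on $p$ and $r$.
\end{lemma}

\begin{proof}
See Section~\ref{con}.
\end{proof}

\begin{proposition}\label{plane}
There is $\eta_0>0$ such that, for $\|s\|_{\mathcal B_1}\le\eta_0$, the system \eqref{g0}, \eqref{g1} has a unique small solution $(g_0,\hat g_1)\in\mathcal B\times\mathcal D$. Its norm is $\lesssim\|s\|_{\mathcal B_1}$, and
\begin{equation}\label{zstar}
|\partial_\xi^k\hat z_*|_{E_1}\lesssim\|s\|_{\mathcal B_1}\xx^{-4}\qquad(|k|\le2).
\end{equation}
The real function $g[s]=g_0+g_1$ solves \eqref{far}, and $|g[s]-g[s']|\lesssim\|s-s'\|_{\mathcal B_1}G$.
\end{proposition}

\begin{proof}
The symbol $\hat S=(i\xi\cdot v+\nu)^{-1}$ and its derivatives of order at most two are bounded by $C\vv^{-1}\phi_\xi$, where $\phi_\xi=\min\{1,\vv/|\xi\cdot v|\}$. Using $\phi_\xi\le(\vv/|\xi\cdot v|)^{1/2}$ we find $[\phi_\xi]\lesssim\xx^{-1/10}$. By Lemma~\ref{coll}, $K\hat S$ and these derivatives have norm $\lesssim\xx^{-1/10}$ on $E_1$. Therefore $|\partial^k\hat z_*|_{E_1}\lesssim\|z\|_{\mathcal B_1}\xx^{-4}$.

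By \eqref{R1} and \eqref{meas}, $\|R\hat z_*\|_{\mathcal D}\lesssim\|z\|_{\mathcal B_1}$. Since $PQ=0$, Lemmas~\ref{res} and \ref{conv} give $\|R(\hat f\circledast\hat g)\|_{\mathcal D}\lesssim\|\hat f\|_{\mathcal D}\|\hat g\|_{\mathcal D}$. Also $|g_1|\le\|\hat g_1\|_{L^1}G$. So the right-hand side of the system is the sum of a bounded linear function of $s$ and a bounded quadratic function of $(g_0,\hat g_1)$. The contraction principle gives a small solution, which is real and depends on $s$ in a Lipschitz way.
\end{proof}

The next proposition is the core of the paper. It concerns an arbitrary small localized source.

\begin{proposition}\label{wave}
If $\eta_0$ is small enough and $\|s\|_{\mathcal B_1}\le\eta_0$, then
\[
\Big|g[s](x)-\sum_iW_i(x)\varphi_iM\Big|_E\lesssim\|s\|_{\mathcal B_1}|x|^{-3/5}\qquad(|x|\ge3).
\]
The masses are $m_i=(a_j\int\varphi_i^2M)^{-1}\iint\varphi_is\,dv\,dx$, where $\varphi_iM\in\mathcal N_j$.
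\end{proposition}

\begin{proof}
See Sections~\ref{secdiff} and \ref{secrem}.
\end{proof}

Let $\eps'=\eps^{1/10}$ and $\ell(v)=\min\{1,\delta\vv/|\bar v|\}$.

\begin{proposition}\label{obst}
For small $\eps$ there is a pair $(b,s)$ which, with $g=g[s]$, solves \eqref{nearb} and \eqref{nearbc}. It satisfies $|b|\lesssim e^{-\nu_0|x|}G$ and $\|s\|_{\mathcal B_1}\lesssim\eps'$. The function $F=M+g+b$ is nonnegative, and $|F-M|\lesssim(\eps'+\ell)G$ for $x\in\partial\Omega$ and $v\cdot n<0$.
\end{proposition}

\begin{proof}
See Section~\ref{near}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Take $F$ from Proposition~\ref{obst}. It solves \eqref{B} and \eqref{BC}, and Proposition~\ref{wave} gives \eqref{asy}, hence also \eqref{Inf}.

To identify the masses, let $\varphi M\in\mathcal N$ and let $\phi_\Lambda=\phi(x/\Lambda)$, where $\phi\in C_c^\infty(\R^2)$ equals $1$ near the origin. For large $\Lambda$, equations \eqref{B} and \eqref{far} give
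\[
\mathcal J(\varphi)=-\iint\varphi F\,v\cdot\nabla\phi_\Lambda=\iint\varphi s\,\phi_\Lambda-\iint\varphi b\,v\cdot\nabla\phi_\Lambda .
\]
Letting $\Lambda\to\infty$ we get $\iint\varphi s=\mathcal J(\varphi)$. Now $\mathcal J(\varphi_1)=-D_1$, $\mathcal J(\varphi_2)=\Theta$ and $\mathcal J(\varphi_\pm)=\frac23\Theta-c\,\omega_\pm\cdot(D_1,D_2)$. This yields \eqref{masses}.

By the last bound of Proposition~\ref{obst} and by \eqref{BC}, we have $D_1=\eps(D_1^0+O(\eps'))$ and $\Theta=\eps(\Theta^0+O(\eps'))$. Here $D_1^0$ and $\Theta^0$ are computed on $\partial\mathcal O$, with incoming distribution $M$ and outgoing distribution $\mathcal RM$. Appendix~\ref{appB} shows that $D_1^0>0$ and $\Theta^0/5+D_1^0/(2U)>0$. This proves the last assertion. \qed

\begin{remark}
For $0<U<c$ the same proof applies after deleting the directions $j=\pm$, because the eigenvalues $\xi\cdot\mathbf U\pm c|\xi|$ are then of size $|\xi|$. The far field consists of the wake \eqref{wake} alone. The sonic case is not covered.
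\end{remark}

\section{Convolution with singularities}\label{con}

\begin{proof}[Proof of Lemma~\ref{conv}]
Young's inequality in Lorentz spaces \cite{ON} gives $L^{3/2,\infty}*L^{p,r}\subset L^{q,r}$. By \eqref{meas}, $\varrho^{-1/2}\one_{|\xi|\le1}\in L^{3,\infty}$, and H\"older's inequality \cite{ON} gives $L^{3,\infty}\cdot L^{q,r}\subset L^{p,r}$. For $|\xi|\ge1$ we have $\varrho=1$, and we use that convolution with $\gamma\in L^1$ is bounded on $L^{p,r}$ and on $L^1$. On the unit disk the $L^1$ norm is controlled by the $L^{p,r}$ norm.
\end{proof}

We need one more consequence of \eqref{meas}. Let $1\le p<p_0\le\infty$, $\lambda=\frac32(\frac1p-\frac1{p_0})$, $\lambda'>\lambda$ and $0<r\le1$. Then
\begin{equation}\label{dy}
\|f\|_{L^p(\varrho<r)}\lesssim r^\lambda\|f\|_{L^{p_0,\infty}},\qquad
\|\varrho^{-\lambda'}f\|_{L^p(r\le\varrho<1)}\lesssim r^{\lambda-\lambda'}\|f\|_{L^{p_0,\infty}} .
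\end{equation}
The first bound is H\"older's inequality. The second follows from it by summing over the dyadic values of $\varrho$.

\section{Bounds on the far field}

\subsection{Bounds on the resolvent}\label{secres}

We prove Lemma~\ref{res}. We first work in $\mathcal H$, with norm $\|\cdot\|$, and use the classical facts recalled in Appendix~\ref{appA}. Let $(i\xi\cdot v+L)u=f$ with $\nu u\in\mathcal H$, and put $X=\|Pu\|$ and $Y=\|\nu^{1/2}(1-P)u\|$. We have
\begin{align*}
Y&\lesssim\|f\|+(\|Pf\|X)^{1/2},\\
|\xi|X&\lesssim\|f\|+(1+|\xi|)Y,\\
\min_j|\tau_j|\,X&\lesssim\|Pf\|+|\xi|Y .
\end{align*}
The first line is the energy estimate. The second follows by solving the equation for $\xi\cdot v\,Pu$, because $\|\nu^{-1/2}\xi\cdot v\,\phi\|\gtrsim|\xi|\|\phi\|$ on the finite-dimensional space $\mathcal N$. The third follows by applying $P$ to the equation.

For $|\xi|\le1$ we have $|\xi|^2\le\varrho$, so these bounds give
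\[
\varrho X\lesssim\|Pf\|+|\xi|\|f\|+(\|Pf\|\,\varrho X)^{1/2}.
\]
For $|\xi|\ge1$ the first two give $X\lesssim\|f\|$. Since $Y\lesssim\|f\|+X$ and $\varrho\le2\min\{1,|\xi|\}$, the bound \eqref{R1} holds with the norms of $\mathcal H$. The operator $\hat SK$ is compact, so the Fredholm alternative gives solvability in $\mathcal H$.

Next split $K=K_>+K_<$, where $K_>=\one_{|v|>v_0}K$. By Lemma~\ref{coll} and the boundedness of $K$ on $\mathcal H$, we can fix $v_0$ so that $\nu^{-1}K_>$ has norm at most $\frac12$ both on $E$ and on $\mathcal H$. One Neumann series then defines $R_>=(i\xi\cdot v+\nu-K_>)^{-1}$, both from $E_1$ to $E$ and from $\mathcal H$ to $\nu^{-1}\mathcal H$, uniformly in $\xi\in\R^2$. By \eqref{Car} and the Cauchy--Schwarz inequality, $K_<$ maps $E$ and $\mathcal H$ boundedly into $E_1\cap\mathcal H$.

Given $f\in E_1$, let $u_1=R_>f$ and $f_2=K_<u_1$. Then $(i\xi\cdot v+L)u_1=f-f_2$, so that $Pf_2=Pf-iP(\xi\cdot v\,u_1)$. Let $u_2\in\mathcal H$ solve $(i\xi\cdot v+L)u_2=f_2$. Then $u_2=R_>(f_2+K_<u_2)$ lies in $E$, and $u_1+u_2$ is a solution satisfying \eqref{R1}. A solution $u\in E$ of the homogeneous equation equals $R_>K_<u$, so it lies in $\nu^{-1}\mathcal H$ and vanishes. The identity $u=R_>(Lu+K_<u)$ at $\xi=0$ proves the assertion on $L^{-1}$.

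To prove \eqref{R2}, choose $\phi\in\mathcal N$ with $A(\omega_j)\phi=(P-P_j)f$ and $|\phi|_E\lesssim|f|_{E_1}$. Then $f=P_jf+\omega_j\cdot v\,\phi+f'$ with $Pf'=0$. The first and last terms are handled by \eqref{R1}, as $|\xi|/\varrho\le|\xi|^{-1}$. Writing $\xi=\tau_je_j+k_j\omega_j$, we have
\[
ik_jR(\omega_j\cdot v\,\phi)=\phi-i\tau_jR(e_j\cdot v\,\phi).
\]
In $\Gamma_j$ we have $|\tau_j|\le\varrho$ for $|\xi|\le1$. Hence $(|k_j|+|\tau_j|)\,|R(\omega_j\cdot v\,\phi)|_E\lesssim|\phi|_E$, which gives \eqref{R2}. \qed

\subsection{Bounds on the differences}\label{secdiff}

In the rest of this section $\eta=\|s\|_{\mathcal B_1}$.

\begin{lemma}\label{diff}
If $\eta$ is small and $12|h|\le r<1$, then $\|\Delta_h^2\hat g_1\|_{L^1(\varrho\ge r)}\lesssim\eta|h|r^{-1/2}$.
\end{lemma}

\begin{proof}
With $R_l=R(\xi+lh)$ and $B=ih\cdot v$, the resolvent identity gives
\[
\Delta_hR=-R_1BR_0,\qquad\Delta_h^2R=2R_1BR_2BR_0 .
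\]
If $\varrho(\xi)\ge12|h|$, then $\varrho\ge\varrho(\xi)/2$ on the segment from $\xi$ to $\xi+2h$. For such $\xi$ and $l=1,2$, the operator $\Delta_h^lR$ has norm $\lesssim|h|^l\varrho^{-l-1}$, and norm $\lesssim|h|^l\varrho^{-l-1/2}$ on $\ker P$.

Put $\gamma=|\hat g_1|_E$ and $u=|\Delta_h\hat g_1|_E$. Then $\|\gamma\|_{\mathcal D}\lesssim\eta$, and $\gamma*\gamma$ has norm $\lesssim\eta^2$ in $L^1\cap L^{3,\infty}$.

\emph{The linear problem.} On $\{\varrho\ge12|h|\}$, equations \eqref{D1} and \eqref{zstar} give
\[
u\lesssim\eta|h|\varrho^{-2}\xx^{-4}+|h|\varrho^{-3/2}(\gamma*\gamma)(\cdot+h)+\varrho^{-1/2}(\gamma*u).
\]
We take the norm of $L^1\cap L^{9/8}$, which is finite for $u$ because $\gamma\in\mathcal D$. By \eqref{dy}, with $p_0=\infty$ and $p_0=3$, the first two terms contribute $C\eta|h|^{1/3}$. By Lemma~\ref{conv} the third contributes $C\eta\|u\|_{L^1\cap L^{9/8}}$, which can be absorbed. On $\{\varrho<12|h|\}$, the bound \eqref{dy} with $p_0=3/2$ gives $C\eta|h|^{1/3}$ directly. Therefore
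\[
\|u\|_{L^1\cap L^{9/8}}\lesssim\eta|h|^{1/3}.
\]
By Lemma~\ref{conv} and Young's inequality,
\[
\|\gamma*u\|_{L^1\cap L^{9/5}}\lesssim\eta^2|h|^{1/3},\qquad\|u*u\|_{L^1\cap L^{9/7}}\lesssim\eta^2|h|^{2/3}.
\]

\emph{Second differences.} On $\{\varrho\ge r\}$, equation \eqref{D2} gives
\begin{align*}
|\Delta_h^2\hat g_1|_E\lesssim{}&\eta|h|^2\varrho^{-3}\xx^{-4}+|h|^2\varrho^{-5/2}(\gamma*\gamma)(\cdot+2h)\\
&+|h|\varrho^{-3/2}(\gamma*u)(\cdot+h)+\varrho^{-1/2}(u*u).
\end{align*}
By \eqref{dy}, the integrals of the first three terms are $\lesssim\eta(|h|^2r^{-3/2}+|h|^{4/3}r^{-5/6})$. Hence
\begin{equation}\label{second}
\|\Delta_h^2\hat g_1\|_{L^1(\varrho\ge r)}\lesssim\eta|h|r^{-1/2}+\|\varrho^{-1/2}(u*u)\|_{L^1(\varrho\ge r)} .
\end{equation}
By \eqref{dy} with $p_0=9/7$, the last term is $\lesssim\eta^2|h|^{2/3}r^{-1/6}$. Take $r=12|h|$, and use \eqref{dy} with $p_0=3/2$ on $\{\varrho<r\}$. We obtain $\|\Delta_h^2\hat g_1\|_{L^1}\lesssim\eta|h|^{1/2}$, a bound which is trivial for $|h|\ge1/12$.

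Iterating the identity $\Delta_h=\frac12(\Delta_{2h}-\Delta_h^2)$ now gives $\|u\|_{L^1}\lesssim\eta|h|^{1/2}$. So the last term of \eqref{second} is at most $r^{-1/2}\|u\|_{L^1}^2\lesssim\eta^2|h|r^{-1/2}$.
\end{proof}

\subsection{Bounds on the remainder}\label{secrem}

We prove Proposition~\ref{wave}. Let $J=\int Ps\,dx$. Apply $P$ to $(v\cdot\nabla+L)g_0=z-z_*$ and integrate in $x$. Since $Pz=Ps$, this gives
\begin{equation}\label{J}
P\hat z_*(0)=(2\pi)^{-2}J .
\end{equation}
The masses have been defined so that $P_jJ=a_j\sum m_i\varphi_iM$, the sum being over the modes in $\mathcal N_j$. In particular $|m_i|\lesssim\eta$.

\emph{The approximate solution.} Let $\zeta(t)$ be smooth, equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. For each $j$, in the coordinates $x=te_j+y\omega_j$, put
\[
V_j=\zeta(t)\sum_{\varphi_iM\in\mathcal N_j}W_i\varphi_iM,\qquad C_j=-L^{-1}(\omega_j\cdot v\,\partial_yV_j)+\frac{V_j^2}{2M},\qquad V=\sum_jV_j .
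\]
The corrector $C_j$ is well defined because $P(\omega_j\cdot v)P_j=0$, and it takes values in $E$ by Lemma~\ref{res}.

By self-similarity, $\zeta W_i=\sum_{l\ge0}2^{-l/2}\Psi(2^{-l}t,2^{-l/2}y)$. Here $\Psi=(\zeta(t)-\zeta(t/2))W_i$ is a Schwartz function with seminorms $O(\eta)$. The coefficients of $C_j$ have the same form, with $2^{-l}$ in place of the prefactor $2^{-l/2}$. Transforming term by term and summing, we find, for $|k|\le2$,
\begin{equation}\label{Vhat}
|\partial_\xi^k\hat V_j|_E\lesssim\eta\varrho_j^{-1-|k|}\xx^{-4},\qquad|\hat C_j|_E\lesssim\eta\varrho_j^{-1/2}\xx^{-4}.
\end{equation}
In particular $\|\hat V\|_{\mathcal D}\lesssim\eta$.

For $\varphi M\in\mathcal N$, the second order in $\lambda$ of $Q(Me^{\lambda\varphi},Me^{\lambda\varphi})=0$ gives $Q(\varphi M,\varphi M)=\frac12L(\varphi^2M)$. Therefore
\begin{equation}\label{Y}
(v\cdot\nabla+L)(V_j+C_j)=Q(V_j,V_j)+Y_j,\qquad Y_j=e_j\cdot v\,\partial_tV_j+v\cdot\nabla C_j .
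\end{equation}
By \eqref{Vhat}, $|\hat Y_j|_{E_1}\lesssim\eta\xx^{-4}$.

\emph{The coefficients.} We compute $P_j(\omega_j\cdot v\,C_j)$. For $j=0$ we have $\omega_0\cdot v=w_2$. The operator $P_0w_2L^{-1}w_2P_0$ is diagonal by parity in $w$, with eigenvalues $\mu$ and $\frac25\kappa$. The quadratic term is odd in $w_2$ and does not contribute.

For $j=\pm$ put $w_\omega=\omega_\pm\cdot w$, so that $\omega_\pm\cdot v=w_\omega-c$. Then
\[
(w_\omega-c)\varphi_\pm=\tfrac13w_\omega(|w|^2-5)+c\big(w_\omega^2-\tfrac13|w|^2\big).
\]
By parity and isotropy, the diffusion coefficient is $\frac3{10}(\frac49\kappa+\frac43c^2\mu)=d$. Gaussian integration gives $\int w_\omega\varphi_\pm^3M=\frac{50}3c$ and $\int\varphi_\pm^3M=\frac{110}9$. So the quadratic coefficient is $\frac3{10}\cdot\frac12(\frac{50}3-\frac{110}9)c=\beta$.

These are the coefficients of the equations satisfied by \eqref{wake} and \eqref{mach}. With \eqref{PP} we conclude that
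\[
P_j\big(e_j\cdot v\,\partial_tV_j+\omega_j\cdot v\,\partial_yC_j\big)=\sum_{\varphi_iM\in\mathcal N_j}\big(a_j\zeta'W_i+\beta_i(\zeta^2-\zeta)\partial_y(W_i^2)\big)\varphi_iM,
\]
where $\beta_1=\beta_2=0$ and $\beta_\pm=\beta$. This is a Schwartz function with integral $P_jJ$. The remaining term of $Y_j$ is $e_j\cdot v\,\partial_tC_j$, whose transform is $O(\eta|\tau_j|^{1/2})$. Thus, for $\xi\in\Gamma_j$ with $|\xi|\le1$,
\begin{equation}\label{PY}
P_j\hat Y_j=(2\pi)^{-2}P_jJ+O(\eta|\xi|^{1/2}),\qquad P_j\hat Y_l=O(\eta|\xi|^{1/2})\quad(l\ne j).
\end{equation}
For the second bound we used \eqref{PP}, and the fact that $|\xi|\varrho_l^{-1/2}\lesssim|\xi|^{1/2}$ in $\Gamma_j$.

\emph{The residual.} Let $I=\sum_{j\ne l}Q(V_j,V_l)$. Each $V_j$ is Gaussian in $y/\sqrt t$, and the vectors $\omega_j$ are pairwise independent. So $I$ is a Schwartz function of size $O(\eta^2)$, and $PI=0$. By \eqref{Y},
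\[
\mathbf r:=R(\hat z_*+\hat V\circledast\hat V)-\hat V=\sum_j\hat C_j+Rf,\qquad f=\hat z_*+\hat I-\sum_j\hat Y_j .
\]
We have $|f|_{E_1}\lesssim\eta\xx^{-4}$. By \eqref{zstar}, \eqref{J} and \eqref{PY}, we also have $|P_jf|_E\lesssim\eta|\xi|^{1/2}$ for $\xi\in\Gamma_j$ with $|\xi|\le1$. Lemma~\ref{res} therefore gives $|\mathbf r|_E\lesssim\eta|\xi|^{-4}$ for $|\xi|\ge1$, and
\[
|\mathbf r|_E\lesssim\eta\Big(|\xi|^{-1}+\sum_j|\xi|^{1/2}\varrho_j^{-1}\Big)\qquad\text{for }|\xi|\le1 .
\]
The inequality $|\xi|^{1/2}\varrho_j^{-1}>\lambda$ forces $|\xi|<\lambda^{-2/3}$ and $|\tau_j|<\lambda^{-4/3}$, so it holds on a set of measure at most $4\lambda^{-2}$. Hence $\mathbf r$ has norm $\lesssim\eta$ in $L^{3/2,\infty}\cap L^{2,\infty}$.

\emph{The second linear problem.} The remainder $X=g_1-V$ satisfies $\hat X\in\mathcal D$ and
\[
\hat X=\mathbf r+\mathfrak L\hat X,\qquad\mathfrak L\hat X=R\big((\hat g_1+\hat V)\circledast\hat X\big).
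\]
By Lemmas~\ref{res} and \ref{conv}, $\mathfrak L$ has norm $\lesssim\eta$ both on $L^{3/2,\infty}$ and on $L^{2,\infty}$. For small $\eta$ the first bound gives $\hat X=\sum_{l\ge0}\mathfrak L^l\mathbf r$, and the second then gives
\[
\|\hat X\|_{L^{2,\infty}}\lesssim\eta .
\]

\emph{Return to direct space.} Let $12|h|\le r<1$. On $\{\varrho<r\}$ we use \eqref{dy} with $p_0=2$. On $\{\varrho\ge r\}$ we use Lemma~\ref{diff} for $\hat g_1$, and \eqref{Vhat} for $\hat V$. This gives
\[
\|\Delta_h^2\hat X\|_{L^1}\lesssim\eta\big(r^{3/4}+|h|r^{-1/2}+|h|^2r^{-3/2}\big).
\]
For small $|h|$, the choice $r=|h|^{4/5}$ yields the bound $C\eta|h|^{3/5}$. For the other $h$ this bound follows from $\|\hat X\|_{L^1}\lesssim\eta$. Now $\Delta_h^2\hat X$ is the transform of $(e^{-ih\cdot x}-1)^2X$. Choosing $h=\pi x/|x|^2$ we obtain $|X(x)|_E\lesssim\eta|x|^{-3/5}$. Finally, $g_0$ and the functions $(1-\zeta)W_i$ decay exponentially for $|x|\ge3$. \qed

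\section{Bounds on the near field}\label{near}

We prove Proposition~\ref{obst}. Recall that $\delta=\eps^{1/2}$ and $\eps'=\delta^{1/5}$, and put
\[
\Lambda=(\eps')^{-1/3},\qquad\mathsf e=e^{-\nu_0|x|},\qquad\rho=\mathsf e\,(\one_\Sigma+\Lambda\ell).
\]
The function $\vv^{-3}|\bar v|^{-1}$ is integrable. For $|x|\ge\delta$ the obstacle is seen under an angle $O(\delta)$. Hence
\begin{equation}\label{small}
[\ell]\lesssim\eps',\qquad[\one_\Sigma(x,\cdot)]\lesssim\eps'\quad\text{for }|x|\ge\delta .
\end{equation}
Uniformly in $\lambda\ge2\nu_0\vv$, formula \eqref{T} gives
\begin{align}
|\psi|\le G&\ \Longrightarrow\ |\mathcal T_\lambda[0,\psi]|\lesssim\mathsf eG\one_\Sigma,\label{T1}\\
|z|\le\chi\vv G&\ \Longrightarrow\ |\mathcal T_\lambda[z,0]|\lesssim\mathsf eG(\ell+\delta\one_\Sigma)\le\Lambda^{-1}G\rho,\label{T2}\\
|z|\le\vv G\rho&\ \Longrightarrow\ |\mathcal T_\lambda[z,0]|\lesssim G\rho,\label{T3}\\
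|z|\le\vv G&\ \Longrightarrow\ |\mathcal T_\lambda[z,0]|\lesssim G .\label{T4}
\end{align}
Indeed, $\theta_t\le e^{-\nu_0\vv t}e^{-\nu_0|x-x_t|}$, and a ray spends a time at most $2\delta/|\bar v|$ in the support of $\chi$. Also, $(x_t,v)\in\Sigma$ with $t<t_b$ implies $(x,v)\in\Sigma$, and $\one_\Sigma$ vanishes for molecules arriving at the wall. Finally, $\mathcal RG\lesssim G$ and $\mathcal R(G\ell)\lesssim G(\ell+\delta)$.

\emph{The map.} Decrease $\eta_0$ so that $|g[s]|\le G$ for $\|s\|_{\mathcal B_1}\le\eta_0$. For constants $A_1$ and $A_2$, consider the set
\[
\mathcal X=\big\{(b,s):|b|\le\mathsf eG(A_1\one_\Sigma+A_2\ell),\ \|s\|_{\mathcal B_1}\le\eta_0\big\}.
\]
It is complete for the distance $\|(b-b')/(G\rho)\|_\infty+\Lambda\|s-s'\|_{\mathcal B_1}$. With $H=M+g[s]$ and $\lambda=\max\{\nu(H+b),2\nu_0\vv\}$, define
\[
\tilde b=\mathcal T_\lambda[\chi Z,\mathcal RH-H],\qquad\tilde s=(1-\chi)Z .
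\]
By \eqref{T1} we can fix $A_1$ so that the boundary term is at most $(A_1-1)\mathsf eG\one_\Sigma$. By Lemma~\ref{coll} and \eqref{small},
\[
|Z|\lesssim\mathsf e\vv G\,\big(A_1(1+A_1)[\one_\Sigma]+A_2(1+A_1+A_2)\eps'\big).
\]
If $\eps$ is small in terms of $A_1$ and $A_2$, this is at most $C\vv G$ with $C$ independent of $A_2$. So \eqref{T2} allows us to fix $A_2$ such that, for small $\eps$, the function $\tilde b$ obeys the bound defining $\mathcal X$. By \eqref{small} we also have $\|\tilde s\|_{\mathcal B_1}\lesssim\eps'$. Hence $\mathcal X$ is invariant.

\emph{Contraction.} For two points of $\mathcal X$, let $N_b=\|(b-b')/(G\rho)\|_\infty$ and $N_s=\|s-s'\|_{\mathcal B_1}$. Then $|H-H'|\lesssim N_sG$, and
\[
Z-Z'=Q^+(b-b',2H+b+b')+2Q^+(b',H-H')-H\nu(b-b')-(H-H')\nu(b').
\]
Since $\Lambda\eps'=\Lambda^{-2}$, Lemma~\ref{coll} and \eqref{small} give
\[
|Z-Z'|\lesssim(\chi+\Lambda^{-2})(N_b+N_s)\,\mathsf e\vv G,\qquad|\lambda-\lambda'|\lesssim\big(N_s+(\chi+\Lambda^{-2})N_b\big)\vv .
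\]
In particular $\|\tilde s-\tilde s'\|_{\mathcal B_1}\lesssim\Lambda^{-2}(N_b+N_s)$. Furthermore,
\[
\tilde b-\tilde b'=\mathcal T_\lambda\big[\chi(Z-Z')-(\lambda-\lambda')\tilde b',\ \mathcal R(H-H')-(H-H')\big].
\]
We have both $|\tilde b'|\lesssim G$ and $|\tilde b'|\lesssim G\rho$. So the source in this formula is bounded by a multiple of
\[
(N_b+N_s)\chi\vv G+(N_s+\Lambda^{-2}N_b)\vv G\rho .
\]
By \eqref{T1}--\eqref{T3}, $|\tilde b-\tilde b'|\lesssim(\Lambda^{-1}N_b+N_s)G\rho$. The map therefore has Lipschitz constant $O(\Lambda^{-1})$, and it has a fixed point for small $\eps$.

\emph{Removal of the truncation.} At the fixed point $|g|\lesssim\eps'G$. By \eqref{T} and \eqref{T2},
\[
F=M+\one_\Sigma\,\theta_{t_b}(\mathcal RM-M)(x_{t_b},v)+O\big((\eps'+\ell)G\big).
\]
This proves the bound on the incoming trace. The main term is a convex combination of $M$ and $\mathcal RM$, so $F\ge\underline M-C(\eps'+\ell)G$. Hence $\nu(F)\ge(4\nu_0-C\eps')\vv$. For small $\eps$ we get $\lambda=\nu(F)$, so that \eqref{nearb} and \eqref{nearbc} hold.

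\emph{Positivity.} Let $F_+$ and $F_-$ be the positive and negative parts of $F$. Then $F_-$ is supported in $\mathcal Z=\{v:\underline M<C(\eps'+\ell)G\}$, and $[\one_{\mathcal Z}]\to0$ as $\eps\to0$ by dominated convergence. By \eqref{B} and \eqref{BC},
\[
F=\mathcal T_\lambda[Q^+(F,F),0]\ge-2\,\mathcal T_\lambda[Q^+(F_+,F_-),0].
\]
Since $F_+\lesssim G$, Lemma~\ref{coll} and \eqref{T4} give $\|F_-/G\|_\infty\lesssim[\one_{\mathcal Z}]\,\|F_-/G\|_\infty$. So $F_-=0$ for small $\eps$. \qed

\appendix

\section{The collision operator}\label{appA}

We use the following classical facts on hard spheres \cite{CIP,Vil}. The function $\nu$ is comparable to $\vv$. The operator $K$ is compact and self-adjoint on $\mathcal H$. The kernel of $L$ is $\mathcal N$, and $\langle Lf,f\rangle\gtrsim\|\nu^{1/2}(1-P)f\|^2$. The operator $L$ commutes with orthogonal transformations of $w$. Finally, Carleman's representation reads
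\begin{equation}\label{Car}
Q^+(f,g)(v)=\mathrm{const.}\int\frac{f(v')}{|v-v'|}\int_{\Pi(v,v')}g(v_*')\,dv_*'\,dv',
\end{equation}
where $\Pi(v,v')$ is the plane through $v$ orthogonal to $v'-v$.

\begin{proof}[Proof of Lemma~\ref{coll}]
Let $\mathcal E=|v|^2+|v_*|^2$. Then $|v'|^2=\mathcal E/2+\tau$ and $|v_*'|^2=\mathcal E/2-\tau$, where $\tau$ is uniformly distributed, under $d\sigma$, on a symmetric subinterval of $[-\mathcal E/2,\mathcal E/2]$. The function
\[
\langle v'\rangle^{-4}\langle v_*'\rangle^{-4}=\big((1+\mathcal E/2)^2-\tau^2\big)^{-2}
\]
increases with $|\tau|$. So its mean is at most its mean over the whole interval, which is $\lesssim(1+\mathcal E)^{-3}\le\vv^{-6}$. Integrating in $v_*$ gives $Q^+(G,G)\lesssim\vv^{-1}G$.

In \eqref{Car} we have $\int_\Pi G\lesssim e^{-\vartheta(v\cdot e)^2}$, where $e$ is the unit normal of $\Pi$. Also $|v'|^2+(v\cdot e)^2\ge|v|^2$. By the Cauchy--Schwarz inequality,
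\[
Q^+(G\phi,G)\lesssim e^{-\vartheta|v|^2}\int\frac{\phi(v')\langle v'\rangle^{-4}}{|v-v'|}\,dv'\lesssim\vv^4G\,[\phi]^{5/2}.
\]
The geometric mean of this bound and the first one, with weights $2/5$ and $3/5$, is $[\phi]\vv G$. The bound on $\nu(G\phi)$ is immediate.
\end{proof}

\section{The free molecular fluxes}\label{appB}

The quantities $D_1^0$ and $\Theta^0$ are affine in $\alpha$, so it suffices to consider $\alpha=0$ and $\alpha=1$. Integrals without indicated variable are over $\partial\mathcal O$. Put $\varsigma=\mathbf U\cdot n$, so that $\int\varsigma=0$. Let $\gamma$ be the standard Gaussian density on $\R$.

For $\alpha=0$ no heat is exchanged, so $\Theta^0=UD_1^0=-2\int\varsigma\,p(\varsigma)$, with $p(\varsigma)=\int_\R(\varsigma+z)_-^2\gamma(z)\,dz$. This is positive because $p$ is strictly decreasing.

For $\alpha=1$ let $N(\varsigma)=\int_\R(\varsigma+z)_-\gamma(z)\,dz$ be the incoming mass flux, and let $\lambda=\sqrt{\pi T/2}$. The incoming molecules carry the fluxes $N'n$ of $w$ and $3N+N''$ of $|w|^2$. The outgoing ones carry $N(\lambda n-\mathbf U)$ and $N(4T-2\lambda\varsigma+U^2)$. Hence
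\[
UD_1^0=\int\big(U^2N-\lambda\varsigma N+\varsigma N'\big),\qquad2\Theta^0=\int\big((4T+U^2-3)N-2\lambda\varsigma N-N''\big).
\]
The function $N$ is decreasing and convex, so $\int\varsigma N\le0\le\int\varsigma N'$. Moreover $N''=\gamma\le\gamma(0)=N(0)$, so Jensen's inequality gives $\int N''\le\int N$. Therefore $D_1^0\ge U\int N>0$ and $2\Theta^0\ge(U^2-4)\int N$. It follows that
\[
\frac{\Theta^0}5+\frac{D_1^0}{2U}\ge\frac{U^2+1}{10}\int N>0 .
\]

\end{document}
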